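# The regularizing effect for systems of two conservation laws and for isentropic gas dynamics with vacuum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a bounded weak solution of a strictly hyperbolic, genuinely nonlinear $2\times2$ system has finite entropy production if and only if it belongs locally to $B^{1/3}_{3,\infty}$. No smallness is assumed. As a consequence, periodic entropy solutions with large data decay in $L^2$ at the optimal rate $1/t$. We also prove that, for every $\gamma>1$, all bounded entropy solutions of the isentropic Euler equations have fractional Sobolev regularity, including those that contain vacuum.

## 1. Introduction

Compensated compactness shows that bounded families of entropy solutions of genuinely nonlinear $2\times 2$ systems are strongly compact [Ta, Di, LPS]. For scalar laws, velocity averaging turns such compactness into fractional regularity [LPT1]. For systems, the kinetic velocity depends on the unknown solution. This obstruction was noted in [LPT2], and fractional regularity has remained open outside special cases.

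### Previous results

* **Scalar laws.** For a uniformly convex flux in one dimension, finite entropy production implies $B^{1/3}_{3,\infty}$ regularity (Golse–Perthame [GP]), and this is optimal [DW]. For the eikonal equation the two properties are equivalent [GhL].
* **General $2\times2$ systems.** Glimm and Lax [GL] constructed solutions that become $BV$, for data of small oscillation. For large solutions, Ancona, Marconi and Talamini [AMT1] proved a Liouville theorem and deduced vanishing mean oscillation outside a set of dimension at most one. Talamini proved continuity in time [T1] and strong traces [T2]. These results give no fractional differentiability.
* **Isentropic gas dynamics.** Fractional regularity is known for $\gamma=3$, where the kinetic equation has constant coefficients [LPT2, AMT2]. For $1<\gamma<3$, Golse [Go] obtained a logarithmic modulus of continuity for a class of admissible solutions away from vacuum. For $\gamma\ne3$, Erceg, Karlsen and Mitrović [EKM, Theorem 4.5] proved fractional regularity of $\rho$ and $\rho u$, *assuming* fractional regularity of $u$.
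* **Periodic solutions.** The decay rate $1/t$ is known for the small solutions of [GL]. For large data, Chen and Frid [CF] proved decay without a rate.

### New results

Write $Q_r=(-r,r)^2$ and $D_hU=U(\cdot+h)-U$ for $h\in\mathbb R^2$. Consider
$$\partial_tU+\partial_xF(U)=0. \tag{1.1}$$
Let $\mathcal U\subset\mathbb R^2$ be a bounded connected open set, and let $K\subset\mathcal U$ be compact. We assume that, near $\overline{\mathcal U}$, the flux $F$ is smooth and there is a smooth global coordinate system of Riemann invariants $(w,z)$ with
$$\nabla w\,DF=\lambda_1\nabla w,\qquad \nabla z\,DF=\lambda_2\nabla z,\qquad \lambda_1<\lambda_2,\qquad \partial_w\lambda_1>0,\qquad \partial_z\lambda_2>0 .$$

An *entropy pair* is a $C^2$ pair $(\eta,q)$ on $\mathcal U$ with $\nabla q=\nabla\eta\,DF$ and $\|\eta\|_{C^2(\mathcal U)}<\infty$. Put $\mu_\eta=\partial_t\eta(U)+\partial_xq(U)$. A weak solution has *finite entropy production* if there is a Radon measure $\mu\geq0$ such that
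$$|\mu_\eta|\le\|\eta\|_{C^2(\mathcal U)}\,\mu\qquad\text{for all entropy pairs.} \tag{1.2}$$
It is an *entropy solution* if $\mu_\eta\le0$ whenever $D^2\eta\ge0$. If a uniformly convex entropy $\eta_*$ exists, every entropy solution satisfies (1.2) with $\mu=-C\mu_{\eta_*}$, because $C\|\eta\|_{C^2}\eta_*\pm\eta$ is convex.

**Theorem A.** *There is $C=C(F,\mathcal U,K)$ with the following property. If $U:Q_5\to K$ is a weak solution satisfying (1.2), then for all $\bar U\in K$ and $|h|\le1$,*
$$\int_{Q_1}|D_hU|^3\le C|h|\Big(\mu(Q_5)+\int_{Q_5}|U-\bar U|^2\Big). \tag{1.3}$$
*Conversely, every $K$-valued weak solution in $B^{1/3}_{3,\infty,\mathrm{loc}}$ has finite entropy production.*

A single shock shows that the power of $|h|$ is optimal, even for entropy solutions. The theorem gives $U\in W^{s,3}_{\rm loc}$ for all $s<1/3$. By standard capacity theory [AH], the non-Lebesgue points of $U$ therefore have Hausdorff dimension at most one.

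**Corollary B.** *Suppose that $K$ is convex and that a uniformly convex entropy exists. Let $U:(0,\infty)\times\mathbb R\to K$ be an entropy solution that is $1$-periodic in $x$, with mean $\bar U$. Then*
$$\|U(t)-\bar U\|_{L^2(0,1)}\le C/t\qquad\text{for a.e. }t>0,$$
*with $C$ independent of $U$.*

Sawtooth solutions of two uncoupled Burgers equations show that this rate is optimal.

At vacuum, gas dynamics loses strict hyperbolicity and only weak entropies are available. Let
$$\gamma>1,\qquad \theta=\frac{\gamma-1}2,\qquad \alpha=\frac{3-\gamma}{2(\gamma-1)},\qquad\text{so that}\quad 2\alpha+1=\frac1\theta .$$
Consider
$$\partial_t\rho+\partial_x(\rho u)=0,\qquad \partial_t(\rho u)+\partial_x\Big(\rho u^2+\frac{\theta^2}{\gamma}\rho^\gamma\Big)=0. \tag{1.4}$$
The kinetic density and its flux are
$$\chi(\xi)=n_\alpha\big(\rho^{2\theta}-(\xi-u)^2\big)^\alpha\,\mathbf 1_{|\xi-u|<\rho^\theta},\qquad \psi(\xi)=\big(\theta\xi+(1-\theta)u\big)\chi(\xi),$$
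where $n_\alpha$ is chosen so that $\int\chi\,d\xi=\rho$. As in [LPT2], an *entropy solution* is one that satisfies
$$\partial_t\int G\chi\,d\xi+\partial_x\int G\psi\,d\xi\le0\qquad\text{for every convex }G\in C^2(\mathbb R).$$
We set $u=0$ at vacuum.

**Theorem C.** *For every $\gamma>1$ there is $s=s(\gamma)>0$ such that every entropy solution of (1.4) in $Q_4$ with $|u|+\rho^\theta\le M$ satisfies*
$$\int_{Q_1}\big(|D_h\rho|+|D_h(\rho u)|\big)\le C(\gamma,M)\,|h|^s,\qquad |h|\le1 .$$
*In particular, $\rho,\rho u\in W^{s'/p,p}_{\rm loc}$ for all $0<s'<s$ and $1\le p<\infty$.*

This removes the regularity hypothesis from [EKM, Theorem 4.5]. We do not claim that $s(\gamma)$ is optimal.

### Method

All estimates come from one identity, which extends the interaction identity used in [GP]. The new feature is that the distance between two points is measured by the amount of an entropy lying between them.

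For Theorem A we use the kinetic entropies of Perthame and Tzavaras [PT]. As in [AMT1], we play the hypograph of a Riemann invariant against its epigraph. For Theorem C we construct a substitute for the epigraph by applying a fractional Laplacian in $\xi$ to $\chi$.

## 2. An interaction identity

For fields $f=(f_0,f_1)$ and $g=(g_0,g_1)$, write
$$\operatorname{div}f=\partial_tf_0+\partial_xf_1,\qquad f\wedge g=f_0g_1-f_1g_0 .$$
The symbol $\iiint$ denotes integration in $dt\,dx\,dy$ over $\{x<y\}$. The symbol $\iiint_r$ denotes its restriction to $(t,x),(t,y)\in Q_2$ with $y-x<r$. We suppress $t$ from the notation.

**Lemma 1.** *Let $f,g,k^1,\dots,k^n\in C_c^\infty(\mathbb R^2;\mathbb R^2)$ and $\Phi\in C^1(\mathbb R^n)$. Put $Y^j=\int_x^yk_0^j$. Then*
$$\begin{aligned}&\Phi(0)\int f\wedge g+\sum_j\iiint\partial_j\Phi(Y)\big[(f\wedge k^j)(x)g_0(y)-f_0(x)(g\wedge k^j)(y)\big]\\&\quad=-\iiint\Big\{\Phi(Y)\big[\operatorname{div}f(x)\,g_0(y)+f_0(x)\operatorname{div}g(y)\big]+\sum_j\partial_j\Phi(Y)f_0(x)g_0(y)\int_x^y\operatorname{div}k^j\Big\}.\end{aligned} \tag{2.1}$$

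*Proof.* We have
$$\partial_tY^j=k_1^j(x)-k_1^j(y)+\int_x^y\operatorname{div}k^j,\qquad \partial_xY^j=-k^j_0(x),\qquad \partial_yY^j=k_0^j(y).$$
Apply the divergence theorem on $\{x<y\}\subset\mathbb R^3$ to the field
$$\Phi(Y)\big(f_0(x)g_0(y),\ f_1(x)g_0(y),\ f_0(x)g_1(y)\big).$$
Its outward flux through $\{x=y\}$ is $-\Phi(0)\int f\wedge g$. ∎

We will apply (2.1) to fields $\zeta f(U)$, where $\zeta$ is a cutoff. This always means that we apply it to $\zeta\,(f(U)*\varphi_\varepsilon)$, with a nonnegative space-time mollifier $\varphi_\varepsilon$, and let $\varepsilon\to0$. Terms containing no derivative of $f(U)$ converge by dominated convergence. Linear pointwise inequalities survive mollification, and (1.2) becomes a pointwise bound by $\mu*\varphi_\varepsilon$.

## 3. Strictly hyperbolic systems

In §§3.1–3.3 we identify $U$ with $(w,z)$ and use the distance $|U-U'|=|w-w'|+|z-z'|$, which is equivalent to the original one on $K$. Put
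$$\mathcal E=\mu(Q_5)+\int_{Q_5}|U-\bar U|^2 .$$
Choose $M$ with $\overline{\mathcal U}\subset[-M+1,M-1]^2$. Extend $\lambda_1<\lambda_2$ smoothly from $\overline{\mathcal U}$ to $[-M,M]^2$. Entropy pairs are the solutions of
$$\partial_wq=\lambda_1\partial_w\eta,\qquad \partial_zq=\lambda_2\partial_z\eta .$$
Each construction below for $w$ has a symmetric counterpart for $z$.

### 3.1. Entropies

For $|\xi|\le M$, let $\Theta(\xi,\cdot)$ solve the linear Goursat problem
$$\partial_z(\lambda_1\partial_w\Theta)=\partial_w(\lambda_2\partial_z\Theta),\qquad \Theta|_{z=-M}=1,\qquad \Theta|_{w=\xi}=\exp\int_{-M}^z\frac{\partial_z\lambda_1}{\lambda_2-\lambda_1}(\xi,z')\,dz' .$$
The solution exists on the whole square and is smooth in $(\xi,w,z)$; see [PT] and [Se, §9.3].

On $\{w=\xi\}$ we have $\partial_z(\lambda_1\Theta)=\lambda_2\partial_z\Theta$. We can therefore normalize the flux $\Xi$ of $\Theta$ so that $\Xi=\lambda_1\Theta$ on that line. Write $p(\xi,U)=(\Theta,\Xi)$.

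For $G\in C^1$, differentiation shows that $\int_{-M}^wGp\,d\xi$ and $\int_w^MGp\,d\xi$ are entropy pairs, with $C^2$ norm at most $C\|G\|_{C^1}$. By approximation, for every Lipschitz $G$,
$$\Big|\operatorname{div}\int_{-M}^wG(\xi)p(\xi,U)\,d\xi\Big|+\Big|\operatorname{div}\int_w^MG(\xi)p(\xi,U)\,d\xi\Big|\le C\|G\|_{W^{1,\infty}}\,\mu. \tag{3.1}$$

Near $\xi=w$ we have $\Theta\ge c>0$, and we put $v=\Xi/\Theta$. At $\xi=w$ we have $v=\lambda_1$ and $\partial_wv=(\lambda_1-v)\partial_w\Theta/\Theta=0$. Hence
$$\partial_\xi v=\partial_w\lambda_1\qquad\text{at }\xi=w. \tag{3.2}$$
Consequently
$$p(\xi,U)\wedge p(\xi',U)=(\xi'-\xi)\,W(\xi,\xi',U),$$
where $W$ is smooth and $W(w,w,U)\ge c>0$ for $U\in K$.

Given a level $\ell\in[-M,M]$, let $I^+=\{\xi:\ell<\xi<w\}$ and $I^-=\{\xi:w<\xi<\ell\}$. Define the entropy pairs
$$a^\pm(U)=\int_{I^\pm}|\xi-\ell|^Np(\xi,U)\,d\xi,\qquad b^\pm(U)=\int_{I^\pm}(\xi-\ell)|\xi-\ell|^Np(\xi,U)\,d\xi .$$

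**Lemma 2.** *There is $N\ge2$ such that, uniformly in $\ell$ and $U\in K$, with $s=(w-\ell)_\pm$,*
$$a_0^\pm\ge cs^{N+1},\qquad |b_0^\pm|\le Ca_0^\pm,\qquad a^\pm\wedge b^\pm\ge cs^{2N+4}.$$

*Proof.* Substitute $\xi=\ell\pm s\tau$ and symmetrize. This gives
$$a_0^\pm=s^{N+1}\int_0^1\tau^N\Theta\,d\tau,\qquad a^\pm\wedge b^\pm=\frac{s^{2N+4}}2\int_0^1\!\!\int_0^1(\tau\tau')^N(\tau-\tau')^2\,W\,d\tau\,d\tau' .$$
Here $\Theta\ge c-C(1-\tau)$ and $W\ge c-C(2-\tau-\tau')$, with constants independent of $N$. As $N\to\infty$, the normalized weights concentrate at $\tau=1$ and at $\tau=\tau'=1$ respectively. This proves the first and third bounds for a fixed large $N$. The second follows from $|b_0^\pm|\le Cs^{N+2}$. ∎

### 3.2. Large oscillations

**Proposition 3.** *For every $\delta>0$ there are $C_\delta,r_\delta>0$ such that*
$$\iiint_r\mathbf 1_{|U(x)-U(y)|>\delta}\le C_\delta r^2\mathcal E\qquad\text{for }r\le r_\delta .$$

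*Proof.* Constants in this proof may depend on $\delta$. By symmetry it suffices to treat pairs with $|w(x)-w(y)|>\delta/2$. Put $d=\delta/8$. For such a pair there is a level $\ell\in\bar w+d(\mathbb Z+\frac12)$ such that one of the two values exceeds $\ell+d$ and the other is below $\ell-d$.

Only finitely many levels occur, so fix one. We assume $\ell>\bar w$; otherwise exchange the superscripts $+$ and $-$ below. Since $\ell-\bar w\ge d/2$, on $K$ we have
$$|a^+|+|b^+|\le C|U-\bar U|^2,\qquad a_0^-+C|U-\bar U|^2\ge c. \tag{3.3}$$

Choose nonnegative cutoffs $\zeta\in C_c^\infty(Q_3)$ and $\tilde\zeta\in C_c^\infty(Q_5)$, equal to $1$ on $Q_2$ and $Q_4$ respectively. Put
$$a=\zeta a^+(U),\qquad b=\zeta b^+(U),\qquad k=\tilde\zeta a^-(U),\qquad e=a+k,\qquad E=\int_x^ye_0 .$$
At every point either $k=0$ or $a=b=0$. Thus $a\wedge k=b\wedge k=0$.

Apply (2.1) with $k^1=e$ and $\Phi(E)=(R-E)_+^2$, first to $(f,g)=(b,k)$ and then to $(f,g)=(k,b)$. The left sides are
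$$2\iiint(R-E)_+(a\wedge b)(x)\,k_0(y)\qquad\text{and}\qquad-2\iiint(R-E)_+k_0(x)\,(a\wedge b)(y). \tag{3.4}$$
Both integrands are nonnegative.

To bound the right sides, regard $E$ as a distance on each time slice. We have $|b_0|+k_0\le Ce_0$. Moreover, the integral of $e_0$ over the points at $E$-distance less than $R$ from a given point is at most $2R$. Each right side is therefore bounded in absolute value by
$$CR^3\int_S\big(|\operatorname{div}a|+|\operatorname{div}b|+|\operatorname{div}k|\big),$$
where $S\subset Q_5$ is the set of points at $E$-distance less than $R$ from $\operatorname{supp}b$.

By (1.2) and (3.3), this integral is at most $C\mathcal E+C|S\setminus Q_4|$. If $S\setminus Q_4$ meets the slice at time $t$, then $|t|<3$, and the integral of $k_0$ over $(3,4)$ or over $(-4,-3)$ is less than $R$. For small $R$, (3.3) then forces $\int_{-4}^4|U-\bar U|^2dx\ge c$. Hence $|S\setminus Q_4|\le C\mathcal E$.

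Both integrals in (3.4) are thus at most $CR^3\mathcal E$. Take $R=Cr$, with $C$ so large that $E\le R/2$ whenever $y-x<r$. Lemma 2 now gives the claim. ∎

### 3.3. Proof of (1.3)

Here $c$ and $C$ are independent of the level $\ell$ and of a small parameter $\delta$, which is fixed at the end.

**Step 1: an adapted distance.** Since $\Theta(\ell,U)\ge c-C|w-\ell|$, Lemma 2 gives a constant $C_0$ such that the entropy pair
$$e^\ell=p(\ell,\cdot)+C_0(a^++a^-)$$
satisfies $c\le e^\ell_0\le C$ on $K$. For $\xi$ near $w$ put
$$\sigma(\xi,U)=\frac{e^\ell(U)\wedge p(\xi,U)}{\Theta(\xi,U)}=e_0^\ell\,v-e_1^\ell .$$
This is the kinetic velocity in the Lagrangian coordinate defined by $e^\ell$.

By (3.2), $\partial_\xi\sigma\ge c$ for $U\in K$ and $\xi$ near $w$. Also $\sigma(\ell,U)=O(|w-\ell|^{N+1})$, so $\nabla_U\sigma$ vanishes at $\xi=w=\ell$ for every $z$. Since $\sigma$ is bounded in $C^2$,
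$$|\nabla_U\sigma(\xi,U)|\le C\big(|\xi-\ell|+|w-\ell|\big). \tag{3.5}$$
This cancellation removes the influence of $z$ on the speed of $w$ to leading order.

**Step 2: an almost positive interaction.** Choose a smooth $0\le\vartheta\le1$ that equals $1$ for $|\xi-\ell|\le2\delta$ and vanishes for $|\xi-\ell|\ge3\delta$. Define
$$B_\ell(U,U')=\iint_{w'<\xi'<\xi<w}\vartheta(\xi)\vartheta(\xi')\Big[\big(e^\ell(U)\wedge p(\xi,U)\big)\Theta(\xi',U')-\Theta(\xi,U)\big(e^\ell(U')\wedge p(\xi',U')\big)\Big]d\xi\,d\xi' .$$

Suppose $U,U'\in K$ and $|U-U'|\le\delta$. If $|w-\ell|>4\delta$, then $B_\ell=0$. Otherwise the bracket equals
$$\Theta(\xi,U)\,\Theta(\xi',U')\,\big[\sigma(\xi,U)-\sigma(\xi',U')\big],$$
and Step 1 gives
$$\sigma(\xi,U)-\sigma(\xi',U')\ge c(\xi-\xi')-C\delta|U-U'| .$$
Since $B_\ell$ is bounded, it follows that for all $U,U'\in K$,
$$B_\ell(U,U')\ge c(w-w')_+^3\mathbf 1_{|w-\ell|\le\delta}-C\delta|U-U'|^3\mathbf 1_{|w-\ell|\le4\delta}-C\,\mathbf 1_{|U-U'|>\delta}. \tag{3.6}$$

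**Step 3: the identity.** Now let $\zeta=\zeta_0^3$, where $\zeta_0\in C_c^\infty(Q_2;[0,1])$ equals $1$ on $Q_{3/2}$. Apply (2.1) with
$$f=\zeta\,p(\xi,U)\mathbf 1_{\xi<w},\qquad g=\zeta\,p(\xi',U)\mathbf 1_{\xi'>w},\qquad k^1=\tilde\zeta\,e^\ell(U),\qquad\Phi(E)=(r-E)_+^2 .$$
Multiply by $\vartheta(\xi)\vartheta(\xi')$ and integrate over $\xi'<\xi$, before removing the mollification. In the limit $f\wedge g=0$. With $E_\ell=\int_x^ye_0^\ell(U)$, we claim that this gives
$$\Big|\iiint(r-E_\ell)_+\,\zeta(x)\zeta(y)\,B_\ell(U(x),U(y))\Big|\le C_\delta r^3\mathcal E. \tag{3.7}$$

The integral in (3.7) is half the left side of (2.1). On the right side of (2.1), only pairs with $y-x\le Cr$ contribute, and there are three kinds of terms.

* *The divergence falls on a kinetic field.* Take the one in $f$. For fixed $(t,y)$ it is integrated in $\xi$ against
$$G(\xi)=\vartheta(\xi)\int_{-M}^\xi\vartheta(\xi')\,g_0(t,y;\xi')\,d\xi' ,$$
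and $\|G\|_{W^{1,\infty}}\le C_\delta$. By (3.1), the contribution is at most $C_\delta r^3\mu(Q_5)$. The kinetic field in $g$ is treated in the same way.
* *The derivative falls on $\zeta$.* In the limit, the kinetic variables are restricted to $w(y)<\xi'<\xi<w(x)$. The contribution is at most $Cr^2\iiint_{Cr}|w(x)-w(y)|^2\le Cr^3\mathcal E$.
* *The term containing $\operatorname{div}k^1$.* Since $|\Phi'|\le2r$ and $\tilde\zeta=1$ on $Q_2$, it is at most $Cr^3\mu(Q_5)$.

This proves (3.7). Exchanging $f$ and $g$ gives the same bound for $B_\ell(U(y),U(x))$.

**Step 4: absorption.** For points in $Q_2$,
$$\tfrac r2\,\mathbf 1_{y-x<cr}\le(r-E_\ell)_+\le r\,\mathbf 1_{y-x<Cr}.$$
Insert (3.6) in (3.7) and sum over $\ell\in\delta\mathbb Z$ with $|\ell|\le M-\frac12$. Each value of $w$ lies within $\delta$ of at least one level, and within $4\delta$ of at most nine. Add the estimate for the opposite order of $x$ and $y$, and the two estimates for $z$. By Proposition 3, for small $r$,
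$$\iiint_{cr}\zeta(x)\zeta(y)|U(x)-U(y)|^3\le C\delta\iiint_{Cr}\zeta(x)\zeta(y)|U(x)-U(y)|^3+C_\delta r^2\mathcal E. \tag{3.8}$$

Put $V=\zeta_0^2(U-\bar U)$ and $\Omega(r)=\int_0^r\|D_{(0,s)}V\|_{L^3}^3\,ds$. We have
$$V(x)-V(y)=\zeta_0(x)\zeta_0(y)\big(U(x)-U(y)\big)+\big(\zeta_0(x)-\zeta_0(y)\big)\big[\zeta_0(x)(U(x)-\bar U)+\zeta_0(y)(U(y)-\bar U)\big].$$
Hence (3.8) implies
$$\Omega(cr)\le C\delta\,\Omega(Cr)+C_\delta r^2\mathcal E .$$
The triangle inequality gives $\Omega(nr)\le n^4\Omega(r)$ for $n\in\mathbb N$. We can therefore fix $\delta$ so small that the first term on the right is absorbed. This yields $\Omega(r)\le Cr^2\mathcal E$ for small $r$.

Averaging the inequality $\|D_{(0,r)}V\|_3\le\|D_{(0,s)}V\|_3+\|D_{(0,r-s)}V\|_3$ over $s\in(0,r)$, we get
$$\|D_{(0,r)}V\|_3^3\le Cr\mathcal E .$$

**Step 5: time shifts.** Let $U^r$ be the mollification in $x$, at scale $r$, of the conserved variables. Then $\partial_tU^r=-\partial_x(F(U))^r$, so the spatial estimate gives
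$$\|U-U^r\|_{L^3(Q_{5/4})}+r\|\partial_tU^r\|_{L^3(Q_{5/4})}\le C(r\mathcal E)^{1/3}.$$
This controls time shifts of size $r$ and proves (1.3) for small $|h|$. For the remaining $h$, (1.3) follows from $\int_{Q_5}|U-\bar U|^3\le C\mathcal E$. ∎

### 3.4. The converse

We use the commutator argument of [CET], in the conserved variables. Normalize $q$ to vanish at a point of $K$. Multiply $\eta$, $q$ and $F$ by a fixed cutoff that is supported in $\mathcal U$ and equals $1$ near $K$.

Put $U_\varepsilon=U*\varphi_\varepsilon$ and $R_\varepsilon=F(U_\varepsilon)-F(U)*\varphi_\varepsilon$. Then
$$\partial_t\eta(U_\varepsilon)+\partial_xq(U_\varepsilon)=\partial_x\big(\nabla\eta(U_\varepsilon)R_\varepsilon\big)-D^2\eta(U_\varepsilon)(\partial_xU_\varepsilon,R_\varepsilon)+(\nabla q-\nabla\eta\,DF)(U_\varepsilon)\,\partial_xU_\varepsilon .$$
Let $m_\varepsilon^3=\varepsilon^{-2}\int_{|h|<\varepsilon}|D_hU|^3\,dh$. We have
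$$|U_\varepsilon-U|+\varepsilon|\partial_xU_\varepsilon|\le Cm_\varepsilon,\qquad |R_\varepsilon|\le Cm_\varepsilon^2 .$$
The function $\nabla q-\nabla\eta\,DF$ vanishes on a fixed neighbourhood of $K$, so its value at $U_\varepsilon$ is at most $C\|\eta\|_{C^2}m_\varepsilon^2$.

The first term on the right tends to zero in distributions. The other two are bounded by $C\|\eta\|_{C^2}m_\varepsilon^3/\varepsilon$. By hypothesis, $m_\varepsilon^3/\varepsilon$ is bounded in $L^1_{\rm loc}$. Any weak limit $\mu$ of $Cm_\varepsilon^3/\varepsilon$ satisfies (1.2). This completes the proof of Theorem A. ∎

### 3.5. Proof of Corollary B

Subtract from $\eta_*$ its affine part at $\bar U$, so that $\eta_*$ is comparable to $|U-\bar U|^2$ on $K$. The function $\mathcal H(t)=\int_0^1\eta_*(U)\,dx$ has a nonincreasing representative. The $\mu$-mass of one period after time $T$ is at most $C\mathcal H(T)$.

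For $T\ge1$, apply (1.3) to $U_T(t,x)=U(6T+Tt,Tx)$. The bracket in (1.3) is then at most $C\mathcal H(T)$. Average over $h=(0,s/T)$ with $0<s<1$. Jensen's inequality gives
$$\mathcal H(7T)^{3/2}\le C\int_{Q_1}|U_T-\bar U|^3\le C\,\mathcal H(T)/T .$$
Thus $y_n=49^n\mathcal H(7^n)$ satisfies $y_{n+1}^{3/2}\le Cy_n$, and so it is bounded. By monotonicity, $\mathcal H(t)\le Ct^{-2}$. ∎

## 4. Gas dynamics with vacuum

From now on a state is a pair $U=(u,c)$ with $c=\rho^\theta\ge0$. We write
$$z=u-c,\qquad w=u+c,\qquad I_U=[z,w],\qquad v(\xi)=u+\theta(\xi-u),$$
so that $\psi_U=v\chi_U$. Quantities attached to another state $V$ carry the subscript $V$. We assume $M\ge1$. Multiplicative constants may depend on $\gamma$ and $M$ unless stated otherwise. Constants in exponents depend only on $\gamma$.

The functions $\|G''\|_\infty\xi^2/2\pm G$ are convex. Testing the inequality for $\xi^2/2$ with a cutoff therefore gives
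$$\Big|\operatorname{div}\int G\,(\chi_U,\psi_U)\,d\xi\Big|(Q_3)\le C\|G''\|_\infty . \tag{4.1}$$

### 4.1. A conserved density of holes

**Lemma 4.** *There is a positive multiple $L$ of $|D_\xi|^{2\alpha}$ such that the distributions*
$$H_U=1-L\chi_U,\qquad J_U=\xi-L\psi_U$$
*vanish in the interior of $I_U$ and satisfy $J_U'=H_U+vH_U'$ on $\mathbb R$.*

For $0<\alpha<1$, the assertion about $H_U$ is Getoor's formula [Ge].

*Proof.* Let $\chi_*$ be the kinetic density of the state $(0,1)$. Its Fourier transform is $\omega^{-\alpha-1/2}$ times a Bessel function, so
$$|\hat\chi_*(\omega)|\le C(1+|\omega|)^{-\alpha-1}. \tag{4.2}$$
For a tempered distribution $T$,
$$(1-\xi^2)T'+2\lambda\xi T=0\quad\Longleftrightarrow\quad\big(\omega\hat T'+(1+2\lambda)\hat T\big)'+\omega\hat T=0. \tag{4.3}$$
The function $\chi_*$ satisfies (4.3) with $\lambda=\alpha$.

Now let $T=(|D|^{2\alpha}\chi_*)'$, so that $\hat T=i\omega|\omega|^{2\alpha}\hat\chi_*$. Both $\hat T$ and
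$$\omega\hat T'-(2\alpha+1)\hat T=i|\omega|^{2\alpha+2}\hat\chi_*'$$
are locally absolutely continuous. By the equation for $\hat\chi_*$, the derivative of the latter is $-\omega\hat T$. Thus $T$ satisfies (4.3) with $\lambda=-\alpha-1$.

On $(-1,1)$, $T$ is therefore a multiple of the even function $(1-\xi^2)^{-\alpha-1}$. Since $T$ is odd, it vanishes there. Hence $|D|^{2\alpha}\chi_*$ equals a constant $m$ on $(-1,1)$.

By (4.2), $\chi_*\in\dot H^\alpha$. Dilating and mollifying, we approximate $\chi_*$ in this norm by functions in $C_c^\infty(-1,1)$ of integral one. This gives $m=\|\chi_*\|_{\dot H^\alpha}^2>0$. Put $L=m^{-1}|D|^{2\alpha}$. By scaling, $L\chi_U=(L\chi_*)((\xi-u)/c)$, which proves the claim about $H_U$.

Differentiating the symbol of $\partial_\xi L$ gives
$$\partial_\xi L\big((\xi-u)\chi_U\big)=(\xi-u)\,\partial_\xi L\chi_U+(2\alpha+1)L\chi_U .$$
Since $\theta(2\alpha+1)=1$, this yields $J_U'=H_U+vH_U'$. In particular $J_U$ is constant inside $I_U$. The constant is zero because $J_U-uH_U$ is odd about $u$. ∎

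Let $\langle f,g\rangle=\int f\,Lg$ be the corresponding inner product on $\dot H^\alpha$, with norm $\|\cdot\|$. The approximation used above shows that
$$\langle\chi_V,\chi_U\rangle=\rho_V\quad\text{if }I_V\subset I_U,\qquad\text{and in particular}\quad\|\chi_U\|^2=\rho. \tag{4.4}$$
The map $U\mapsto\chi_U$ is continuous into $\dot H^\alpha$, including at vacuum.

Fix an even $\phi\in C_c^\infty(-1,1)$ with $\phi\geq0$ and $\int\phi=1$, and put $\phi_\varepsilon=\varepsilon^{-1}\phi(\cdot/\varepsilon)$. By (4.2), $|\omega|^{2\alpha}|\hat\chi_*|^2\le C\omega^{-2}$. Hence
$$\|\phi_\varepsilon*\chi_V-\chi_V\|^2\le C\rho_V\,\varepsilon/c_V. \tag{4.5}$$

For a state $V$ with $c_V>0$, define
$$\Gamma_V(U)=1-\frac{\langle\chi_V,\chi_U\rangle}{\rho_V},\qquad \Delta_V(U)=\min\Big\{1,\ \frac{(w_V-w)_++(z-z_V)_+}{c_V}\Big\}.$$
Thus $\Gamma_V(U)$ is the average of $H_U$ against $\chi_V$, while $\Delta_V(U)$ measures the failure of the inclusion $I_V\subset I_U$. The distribution $H_U$ need not be nonnegative. The next lemma shows that $\Gamma_V$ can be negative only at states denser than $V$.

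**Lemma 5.** *Put $\nu=1/(2\theta)$. There are $\delta\in(0,\frac16)$ and $c_0,C_0>0$, depending only on $\gamma$, such that*
$$\Gamma_V(U)\ge c_0\,\Delta_V(U)-(c/c_V)^\nu\,\mathbf 1_{T_V}(U),$$
*where $T_V=\{U:\ c\ge(1+10\delta)c_V,\ |u-u_V|\le C_0c\}$.*

*Proof.* By translation and scaling we may take $V=(0,1)$, and we drop the subscript from $\Gamma$ and $\Delta$. Cauchy–Schwarz gives $\Gamma\ge1-c^\nu$. This proves the claim on $T_V$, provided $c_0\le1$.

*Distant states.* Away from the origin, the kernel of $L$ is a multiple of $|\xi|^{-1-2\alpha}$. Also $\rho=c^{1+2\alpha}$. Hence $\Gamma\ge\frac12$ when $|u|\ge C_0\max(c,1)$, for a large constant $C_0$.

*States near $V$.* We use the coordinates $(w,z)$ near $(1,-1)$. If $w\ge1$ and $z\le-1$, then $\Gamma=\Delta=0$. If $w\le1$ and $z\ge-1$, then (4.4) gives $\Gamma=1-c^{1/\theta}\ge c_0\Delta$.

Next consider a small rectangle in $\{w\le1,\ z\le-1\}$ with corner $(1,-1)$. By (4.5), $\Gamma$ is a uniform limit there of the functions $1-\int L(\phi_\varepsilon*\chi_*)\,\chi_U\,d\xi$. These are smooth solutions of the entropy equation
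$$\partial_w\partial_z\eta+\frac{\alpha}{w-z}(\partial_w\eta-\partial_z\eta)=0 .$$
Integrate this equation in $w$ and $z$ from the corner, and integrate the first-order terms by parts. The result is a Volterra equation that involves only undifferentiated values of $\eta$. It passes to uniform limits and has a unique continuous solution.

Therefore $\Gamma$ coincides on the rectangle with the smooth solution of the Goursat problem with data
$$\Gamma=0\ \text{ on }w=1,\qquad \Gamma=1-\Big(\frac{w+1}2\Big)^{1/\theta}\ \text{ on }z=-1 .$$
At the corner $\partial_w\Gamma=-\nu<0$. So $\Gamma\ge c_0(1-w)=c_0\Delta$ on a smaller rectangle. The fourth quadrant is symmetric.

*The remaining states.* We have
$$\Gamma=\tfrac12\|\chi_U-\chi_*\|^2+\tfrac12(1-\rho),$$
which is positive if $c\le1$ and $U\ne V$. Remove the open neighbourhood of $V$ just treated. By continuity and compactness, $\Gamma$ has a positive lower bound on the rest of $\{c\le1+10\delta,\ |u|\le3C_0\}$, provided $\delta$ is small. These cases cover the complement of $T_V$. ∎

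### 4.2. The net mass of holes between nearby particles is small

**Lemma 6.** *Let $a,b,k$ be bounded, compactly supported fields whose divergences are finite measures. Suppose that $|b_0|\le a_0$ and $a\wedge b\ge0$. Put $A=\int_x^ya_0$ and $Y=\int_x^yk_0$. Then for all $R,S>0$,*
$$\begin{aligned}\iiint\mathbf 1_{A\le R/2}\,\min(|Y|,S)\,(a\wedge b)(x)\,a_0(y)\le{}&R^2\big(\|a\wedge k\|_1+\|b\wedge k\|_1\big)\\&+3R^2S\big(\|\operatorname{div}a\|_{\mathcal M}+\|\operatorname{div}b\|_{\mathcal M}\big)+R^3\|\operatorname{div}k\|_{\mathcal M}.\end{aligned}$$

*Proof.* Mollify the fields. Apply (2.1) with $f=b$, $g=k^1=a$, $k^2=k$ and
$$\Phi(A,Y)=(R-A)_+^2\,\Psi(Y),$$
where $\Psi\in C^1$, $\Psi(0)=0$, $0\le\Psi\le S$ and $|\Psi'|\le1$. Then $\Phi(0)=0$, and the term $j=1$ on the left is
$$2\iiint(R-A)_+\Psi(Y)\,(a\wedge b)(x)\,a_0(y).$$
The integral of $a_0$ over the points lying on one side of a given point, at $A$-distance less than $R$, is at most $R$. Hence the other terms are bounded in total by $R$ times the right side of the lemma. Remove the mollification and let $\Psi\to\min(|\cdot|,S)$. ∎

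Given $\kappa\in(0,1)$, call $V$ *admissible* if $c_V\ge\kappa$ and $I_V\subset[-M,M]$. Put
$$O_V=\{U:\ I_U\supset[z_V-\kappa^2,\,w_V+\kappa^2]\},\qquad\beta=\min(1,1/\theta).$$

**Proposition 7.** *There is $\sigma=\sigma(\gamma)>0$ such that, for small $r$, for $r^\sigma\le\kappa<1$, and for admissible $V$,*
$$\iiint_r\mathbf 1_{O_V}(U(x))\,\mathbf 1_{O_V}(U(y))\,\Big|\int_x^y\Gamma_V(U)\Big|\le C\kappa^{-C}r^{2+\sigma}. \tag{4.6}$$

*Proof.* Let $\varepsilon\le\kappa^2/2$ and $\tilde\phi(\xi)=\xi\phi(\xi)$. Using convolution in $\xi$, define
$$a=\phi_\varepsilon*(\chi_U,\psi_U),\qquad b=-\tilde\phi_\varepsilon*(\chi_U,\psi_U),\qquad k=\phi_\varepsilon*(H_U,J_U)=(1,\xi)-(L\phi_\varepsilon)*(\chi_U,\psi_U).$$
For $|\xi|\le M$, these fields are bounded by $C\varepsilon^{-C}$. By (4.1), so are the masses of their divergences in $Q_3$. Moreover $|b_0|\le a_0$, and
$$a\wedge b=\frac\theta{2\varepsilon}\iint\phi_\varepsilon(\xi-\xi_1)\phi_\varepsilon(\xi-\xi_2)(\xi_1-\xi_2)^2\chi_U(\xi_1)\chi_U(\xi_2)\,d\xi_1d\xi_2\ge0. \tag{4.7}$$

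**Step 1: $k$ is almost parallel to both $a$ and $b$.** We claim that for every state with $c\le M$,
$$\int\big(|a\wedge k|+|b\wedge k|\big)\,d\xi\le C\varepsilon^{1+\beta}. \tag{4.8}$$
By Lemma 4, the integrand vanishes unless $\xi$ is within $\varepsilon$ of $z$ or $w$. Since $|a_1-va_0|+|b_1-vb_0|\le C\varepsilon a_0$, it is at most
$$Ca_0\big(\varepsilon|k_0|+|k_1-vk_0|\big). \tag{4.9}$$

Suppose first that $c<2\varepsilon$. Then $\rho\le C\varepsilon^{1+2\alpha}$, so $a_0\le C\varepsilon^{2\alpha}$. Since $\|L\phi_\varepsilon\|_\infty\le C\varepsilon^{-1-2\alpha}$, we also have $|k_0|\le C$ and $|k_1-vk_0|\le C\varepsilon$ for $|\xi-u|\le3\varepsilon$.

Suppose next that $c\ge2\varepsilon$ and $|\xi-w|\le\varepsilon$; the endpoint $z$ is symmetric. Direct integration gives $a_0\le C(c\varepsilon)^\alpha$. By (4.2), $|\omega|^{2\alpha+1}|\hat\chi_*|\le C|\omega|^\alpha$. Fourier inversion therefore gives
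$$\|\phi_\varepsilon*H_U'\|_\infty+\|\tilde\phi_\varepsilon*H_U'\|_\infty\le C\varepsilon^{-1}(c/\varepsilon)^\alpha .$$
By Lemma 4, $k$ vanishes at $\xi=w-\varepsilon$, and
$$\partial_\xi k_0=\phi_\varepsilon*H_U',\qquad\partial_\xi(k_1-vk_0)=(1-\theta)k_0-\theta\varepsilon\,\tilde\phi_\varepsilon*H_U' .$$
Integrating from $w-\varepsilon$, we obtain $\varepsilon|k_0|+|k_1-vk_0|\le C\varepsilon(c/\varepsilon)^\alpha$.

In both cases (4.9) is at most $C\varepsilon\max(c,\varepsilon)^{2\alpha}\le C\varepsilon^\beta$. The relevant $\xi$ form a set of measure at most $4\varepsilon$, so (4.8) follows.

**Step 2: application of Lemma 6.** Multiply the three fields by a cutoff in $C_c^\infty(Q_3;[0,1])$ that equals $1$ on $Q_2$. Apply Lemma 6 with
$$\Lambda=\varepsilon^{-\beta/4},\qquad R=2\Lambda r,\qquad S=C\varepsilon^{-C}r,$$
so that $|Y|\le S$ when $y-x<r$. Then integrate over $\xi\in I_V$.

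If $\xi\in I_V$ and $U(x),U(y)\in O_V$, then (4.7) gives $(a\wedge b)(x)\,a_0(y)\ge C^{-1}\varepsilon\kappa^C$. Together with (4.8), this yields
$$\iiint_r\mathbf 1_{O_V}(U(x))\,\mathbf 1_{O_V}(U(y))\int_{I_V}\mathbf 1_{A\le\Lambda r}\,|Y|\,d\xi\le C\kappa^{-C}r^2\big(\Lambda^2\varepsilon^\beta+\varepsilon^{-C}r\big). \tag{4.10}$$

**Step 3: averaging against $\chi_V$.** For $y-x<r$, (4.5) gives
$$\Big|\rho_V\int_x^y\Gamma_V(U)-\int\chi_V\,Y\,d\xi\Big|\le Cr(\varepsilon/\kappa)^{1/2}.$$
Let $\mathcal B$ be the set of $\xi\in I_V$ at which $A>\Lambda r$ or $\chi_V>\Lambda$. Since $\int A\,d\xi\le Cr$, we have $|\mathcal B|\le C/\Lambda$.

If $\alpha\ge0$, all kinetic densities are uniformly bounded, so $\mathcal B$ is empty for small $\varepsilon$. If $\alpha<0$, then (4.2) shows that $L\chi_*$ is bounded, so $|Y|\le Cr$. In that case also $\|\chi_V\|_{L^2}\le C\kappa^{-1/2}$. Thus in both cases
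$$\int_{\mathcal B}\chi_V|Y|\,d\xi\le Cr(\kappa\Lambda)^{-1/2}.$$

Outside $\mathcal B$ we use $\chi_V\le\Lambda$ and (4.10). The left side of (4.6) is then at most
$$C\kappa^{-C}r^2\big(\varepsilon^{\beta/8}+\varepsilon^{-C_1}r\big),\qquad C_1=C_1(\gamma).$$
Take $\varepsilon=r^{1/(C_1+1)}$ and $\sigma=\beta/(8C_1+8)$. For small $r$, the hypothesis $\kappa\ge r^\sigma$ implies $\varepsilon\le\kappa^2/2$, as required. ∎

### 4.3. Induction on the density and proof of Theorem C

Roughly, Lemma 5 and Proposition 7 say that a solution cannot leave a state near $V$ and quickly return to it without visiting a denser state. We use this to bound the number of excursions from $V$ by the corresponding numbers for denser states.

Fix a small $r$ and a number $\kappa$ with $r^\sigma\le\kappa\le\delta$. Put $\tau=r^{1+\sigma/3}$. For admissible $V$ let
$$P_V=O_V\cap\{U:\ c\le(1+3\delta)c_V\}.$$

**Step 1: covering the denser states.** There is a finite family $\mathcal N(V)$ of admissible states with the following properties.

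1. The sets $P_W$, $W\in\mathcal N(V)$, cover $T_V\cap\{U: I_U\subset[-M,M]\}$.
2. Each $W\in\mathcal N(V)$ satisfies $c_W\ge(1+6\delta)c_V$.
3. Each dyadic range of the ratio $c_W/c_V$ contains at most $C(\gamma)$ members of $\mathcal N(V)$.

To construct it, consider the part of the set in property 1 where $2^j\le c/c_V<2^{j+1}$. Choose in it a maximal family that is $\delta2^{j-1}c_V$-separated for the maximum norm in $(w,z)$. This family has at most $C(\gamma)$ members.

To a member $(u_1,c_1)$ associate $W=(u_1,c_1/(1+2\delta))$. Then $c_W\ge2^{j-1}c_V$, and property 2 holds because $\delta<\frac16$. Every state within $\delta c_W$ of $(u_1,c_1)$ belongs to $P_W$, because $\delta c_W\ge\kappa^2$. This gives property 1.

Since $(w_W-w)_++(z-z_W)_+\ge2(c_W-c)$, property 2 implies
$$\Delta_W\ge\delta\quad\text{on }P_V,\qquad\text{for }W\in\mathcal N(V). \tag{4.11}$$

**Step 2: counting excursions.** Cover $[-\frac32,\frac32]$ by consecutive intervals $X\subset(-2,2)$ of length $r$. Fix one such $X$ and a time $|t|<2$. We identify $P_V$ with $\{x\in X:U(t,x)\in P_V\}$. Define
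$$d_V=\inf_E\Big\{\tau\,n(E)+|P_V\setminus E|+\int_E\Delta_V(U)\,dx\Big\},$$
where $E\subset X$ ranges over finite unions of intervals and $n(E)$ is the number of intervals. Also put
$$Y_V(x)=\int_{\inf X}^x\Gamma_V(U),\qquad e_V=\Big(\frac1\tau\iint_{P_V\times P_V}|Y_V(x)-Y_V(y)|\,dx\,dy\Big)^{1/2}.$$
We claim that, with $C$ depending only on $\gamma$,
$$d_V\le C\Big(\tau+e_V+\sum_{W\in\mathcal N(V)}(c_W/c_V)^\nu\,d_W\Big). \tag{4.12}$$

First, there is a set $P'\subset P_V$ with $|P_V\setminus P'|\le e_V$ on which $Y_V$ oscillates by at most $2\tau$. If $|P_V|\le e_V$, take $P'=\emptyset$. Otherwise, by Chebyshev's inequality, the set $\{x\in P_V:|Y_V(x)-Y_V(y)|\le\tau\}$ works for some $y\in P_V$.

Now choose any competitors $E_W$ for the quantities $d_W$. The set $Z=X\setminus\bigcup_WE_W$ has at most $n=1+\sum_Wn(E_W)$ components $Z_i$. Let $E\subset Z$ be the union of the convex hulls of the sets $P'\cap Z_i$. Then $n(E)\le n$, and (4.11) gives
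$$|P_V\setminus E|\le e_V+\delta^{-1}\sum_W\int_{E_W}\Delta_W(U).$$
The integral of $\Gamma_V(U)$ over each of these hulls is at most $2\tau$. By Lemma 5 and property 1,
$$c_0\int_E\Delta_V(U)\le2\tau n+\int_Z(c/c_V)^\nu\,\mathbf 1_{T_V}(U)\le2\tau n+C\sum_W(c_W/c_V)^\nu\,|P_W\setminus E_W| .$$
Adding these bounds and taking infima over the $E_W$ proves (4.12).

**Step 3: closing the induction.** Put $\mathcal D_V=\int_{-2}^2\sum_Xd_V\,dt$. The integrand is measurable, since the infimum can be restricted to a countable family of sets. Taking $E=\emptyset$ shows that $\mathcal D_V\le16$.

There are at most $C/r$ intervals $X$. By Cauchy–Schwarz and Proposition 7,
$$\int_{-2}^2\sum_X(\tau+e_V)\,dt\le C\frac\tau r+C\kappa^{-C}\Big(\frac{r^{1+\sigma}}\tau\Big)^{1/2}\le C\kappa^{-C}r^{\sigma/3}.$$
For $N>\nu$, let $\mathcal S=\sup_Vc_V^N\mathcal D_V<\infty$, the supremum being over admissible $V$. By (4.12),
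$$\mathcal S\le CM^N\kappa^{-C}r^{\sigma/3}+C(\gamma)\,\mathcal S\,\sup_V\sum_{W\in\mathcal N(V)}(c_W/c_V)^{\nu-N}.$$
By properties 2 and 3, the last supremum tends to zero as $N\to\infty$, at a rate that depends only on $\gamma$. Fix $N=N(\gamma)$ so that the last term is at most $\mathcal S/2$. Since $c_V\ge\kappa$, we obtain
$$\mathcal D_V\le C\kappa^{-C}r^{\sigma/3}\qquad\text{for every admissible }V. \tag{4.13}$$

**Step 4: translations.** Consider the pairs of points $(t,x)$ and $(t,x+\tau)$, with $(t,x)\in Q_{4/3}$. Those that do not lie in a common interval $X$ have measure at most $C\tau/r=Cr^{\sigma/3}$.

For any other pair, label the two states $U$ and $U'$ so that $c\ge c'$. If $c\le2\kappa$, or if $|w-w'|+|z-z'|\le10\kappa^2$, then the two densities and the two momenta differ by at most $C\kappa^\beta$.

In the remaining case, choose $V$ with $w_V,z_V\in\kappa^2\mathbb Z$ and
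$$\kappa^2\le w-w_V<2\kappa^2,\qquad\kappa^2\le z_V-z<2\kappa^2 .$$
Then $V$ is admissible and $U\in P_V$. Because $c\ge c'$,
$$(w-w')_++(z'-z)_+\ge\tfrac12\big(|w-w'|+|z-z'|\big)\ge5\kappa^2 .$$
It follows that $\Delta_V(U')\ge\kappa^2/M$.

Fix $t$, $X$ and $V$, and let $E$ be a competitor for $d_V$. For such a pair, at least one of the following holds:

* the point carrying $U$ lies in $P_V\setminus E$;
* the point carrying $U'$ lies in $E$;
* an endpoint of $E$ lies between the two points.

These pairs therefore have measure at most $C\kappa^{-2}d_V$. There are at most $C\kappa^{-4}$ choices of $V$. Summing over $V$ and $X$, integrating in $t$ and using (4.13), we find
$$\|D_{(0,\tau)}(\rho,\rho u)\|_{L^1(Q_{4/3})}\le C\big(\kappa^\beta+\kappa^{-C}r^{\sigma/3}\big).$$
Choose $\kappa$ to be a sufficiently small positive power of $r$, depending only on $\gamma$. The right side is then at most $C\tau^{s_0}$ for some $s_0=s_0(\gamma)\in(0,1)$, and this holds for all small $\tau$.

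Finally, mollify (1.4) in $x$ at scale $\tau^{1/2}$. The fluxes are bounded, so
$$\|D_{(\tau,0)}(\rho,\rho u)\|_{L^1(Q_1)}\le C\big(\tau^{s_0/2}+\tau^{1/2}\big).$$
Negative shifts are treated in the same way, and the estimate is trivial for shifts bounded away from zero. This proves Theorem C with $s=s_0/2$. ∎
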